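# Smooth isomorphism of intransitive elliptic Lie equations, and a counterexample to Spencer's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Veloso proved that two intransitive Lie equations that are isomorphic along transversals to their orbits are formally isomorphic, and that they are isomorphic if all data are analytic. We determine in which codimensions the word "formally" can be dropped for elliptic equations with $C^\infty$ coefficients. It can be dropped when the orbits have codimension at most one, and in no higher codimension. The negative result rests on an involutive elliptic system on $\mathbb R^4$ that is not locally solvable, which disproves Spencer's conjecture on the local exactness of elliptic complexes. We also extend the local form of Veloso's theorem to singular orbits.

## 1. Introduction

### 1.1 Definitions

All objects are $C^\infty$, and statements about Lie equations concern germs at points $a\in M$ and $a'\in M'$.

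As in [V, Def. 4.2], a *Lie equation* of order $k\ge1$ is a subbundle $R^k\subset J^kTM$ whose prolongation $R^{k+1}$ is a vector bundle, maps onto $R^k$, and satisfies $[R^{k+1},R^{k+1}]\subset R^k$ for the pointwise bracket of jets.

Let $V_x$ be the image of $R^k_x$ in $T_xM$. The *orbits have codimension $c$* if $V$ has constant corank $c$. A submanifold $N\ni a$ is a *transversal* if $T_aN+V_a=T_aM$.

Let $g^k\subset S^kT^*\otimes T$ be the symbol, and $g^j$ ($j\geq k$) its prolongations. The equation is *elliptic* if $g^k$ contains no nonzero element $\xi^k\otimes v$ with $\xi$ real. The symbol is *2-acyclic* if Spencer's $\delta$-complex is exact at $\Lambda^2T^*\otimes g^j$ for all $j\ge k$. In that case $R^k$ is formally integrable [V, Cor. 4.1].

Let $Q^l(M,M')$ be the manifold of invertible $l$-jets, with source $\alpha$ and target $\beta$. A jet $X\in Q^{l+1}$ pushes forward $l$-jets of vector fields by a map $X_*$. The *Cartan form* $\theta$ is defined on a curve $X_s=j^{l+1}_{x_s}h_s$ by
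$$\theta(\dot X_0)=j^l_{x_0}\big(\partial_s|_{s=0}\,h_0^{-1}\circ h_s\big).$$
Given Lie equations $R$ on $M$ and $R'$ on $M'$, call a map $\sigma:Z\to Q^{l+1}(M,M')$ *admissible* if each $\sigma(z)_*$ maps $R^l$ onto $R'^l$ and $\sigma^*\theta$ takes values in $R^l$.

An *isomorphism along transversals* is an admissible $\alpha$-section $\Phi:N\to Q^{k+1}$ such that $\phi=\beta\Phi$ is a diffeomorphism $(N,a)\to(N',a')$. When $N=M$ and $N'=M'$, it is a *formal isomorphism*. Since $\Phi^*\theta$ is the nonlinear Spencer operator $\mathcal D\Phi$, [V, Cor. 2.3] shows that this is exactly Veloso's condition
$$\Phi_*(TN\oplus R^k|_N)=TN'\oplus R'^k|_{N'}.$$

### 1.2 Previous results

Veloso's main theorem [V, Thm. 5.1] says that, for orbits of constant codimension, an isomorphism along transversals extends to a formal isomorphism. The transitive case is due to Goldschmidt [G2]. For analytic data, the Cartan–Kähler theorem then gives an actual isomorphism.

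In the smooth category, the system defining the isomorphisms can be unsolvable, as shown by Guillemin–Sternberg [GS] and Conn [C]. It is known to be solvable for equations of finite type and for transitive flat equations. By Malgrange's theorem [M], together with [G2], it is solvable for elliptic equations that are *analytic or transitive*. See the survey [G3].

The linear counterpart is Spencer's conjecture that the Spencer complex of a formally integrable elliptic operator is locally exact [S]. This is known for analytic coefficients [S], and under additional estimates such as the $\delta$-estimate [Mk, Sw].

To my knowledge, both the conjecture and the smooth intransitive elliptic isomorphism problem have remained open.

### 1.3 New results

**Theorem 1.**

**(a)** *Let $R^k$ and $R'^k$ be smooth elliptic Lie equations with 2-acyclic symbols and orbits of codimension $c\le1$. Let $\Phi$ be an isomorphism along $c$-dimensional transversals. Then there is a germ of a smooth diffeomorphism $h$ with*
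$$h_*R^k=R'^k,\qquad j_a^{k+1}h=\Phi(a),$$
*which maps the orbit of $x\in N$ to the orbit of $\phi(x)$.*

**(b)** *Statement (a) fails for every $c\ge2$. There are two smooth first order elliptic Lie equations, with involutive symbols and orbits of codimension $c$, that are formally isomorphic to every order but not isomorphic. The Lie algebra of solution germs at the base point is abelian for one and nonabelian for the other.*

The case $c=0$ is the theorem of Malgrange and Goldschmidt. The cases $c\geq1$ are new. Part (b) is deduced from the following result.

**Theorem 2.** *On $\mathbb C^2$, with coordinates $(x,z)$, there are a $60\times60$ operator*
$$P=\partial_{\bar x}+A_1(x)\partial_x+A_2(x)\partial_{\bar x}+A_3(x)\partial_z+A_4(x)$$
*and a function $f\in C^\infty(\mathbb C^2,\mathbb C^{60})$ with the following properties. The $A_i$ are smooth and flat at $0$, $|A_1|+|A_2|<1$, and $\partial_{\bar z}f=0$. The system*
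$$Pu=f,\qquad \partial_{\bar z}u=0$$
*has no smooth solution in any neighbourhood of the origin.*

The operators $P$ and $\partial_{\bar z}$ commute. Their Koszul complex is elliptic and formally exact, and the system is involutive (§5). Thus Spencer's conjecture fails, even for a complex that agrees with the Dolbeault complex to infinite order at the origin.

Finally, the formal statement needs no assumption on the orbits.

**Theorem 3.** *For arbitrary Lie equations, possibly with singular orbits, every isomorphism along transversals extends to a formal isomorphism near $a$.*

### 1.4 Results used

Besides Schauder theory and the asymptotics of the Airy function, we use four standard results.

* **(F1)** [M, §6], [V, §4]. Near the unit $1_a$, the algebroids $R^k,R^{k+1}$ integrate to local subgroupoids $G^l\subset Q^l(M,M)$. So do all $R^l$, $l\ge k$, in the formally integrable case. The map $G^{l+1}\to G^l$ is a submersion, and $G^{l+1}$ lies in the prolongation of $G^l$.
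* **(F2)** [G1, Thms. 8.1, 9.1]. A nonlinear equation is formally integrable if its first prolongation maps onto it, its symbol is 2-acyclic, and its first prolonged symbol has constant rank. An analytic formally integrable equation has an analytic solution through each of its points.
* **(F3)** [T, Ch. 14]. If a smooth determined nonlinear system of order $m$ is satisfied by an $m$-jet and is elliptic there, it has a smooth local solution with that jet.
* **(F4)** [N]. If $\mathsf G$ is continuous in $t$ and holomorphic in its other arguments, the Cauchy problem for $u_t=\mathsf G(t,y,u,u_y)$ with analytic initial data has a unique germ of solution that is $C^1$ in $t$ and holomorphic in $y$.

## 2. Admissible maps and Theorem 3

The definition of $\theta$ gives
$$\theta\big((YX)^{\cdot}\big)=\theta(\dot X)+X_*^{-1}\theta(\dot Y).$$
Hence pointwise products and inverses of admissible maps are admissible. So are their pullbacks by smooth maps.

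At $X=j_x^{l+1}h$, the form $\theta$ factors through a surjection
$$\theta_X:T_{\pi_lX}Q^l\to J^l_xT$$
whose kernel is the tangent space of the section $j^lh$. It is computed by translating on the left by $(j^lh)^{-1}$ and subtracting the component along the units.

If $X\in G^{l+1}$, then $j^lh$ is tangent to $G^l$ at $x$ by (F1). So $\theta$ maps $TG^{l+1}$ into $R^l$. For $\xi\in R^{l+1}_{\beta X}$, the right translate $\xi X$ is tangent to $G^{l+1}$, and $\theta(\xi X)=X_*^{-1}\pi_l\xi$. Thus $X_*$ preserves $R^l$, and *every map into $G^{l+1}$ is admissible*.

**Proof of Theorem 3.** By transversality, $\beta:G^{k+1}\cap\alpha^{-1}(N)\to M$ is a submersion at $1_a$. Choose a local section $\sigma$ with $\sigma(x)=1_x$ for $x\in N$. Then $\rho=\alpha\sigma$ is a retraction onto $N$. Define $\sigma'$ and $\rho'$ in the same way.

Both retractions are locally projections of products. So there is a diffeomorphism germ $f$ with $f|_N=\phi$ and $\rho'f=\phi\rho$. For any such $f$, the section
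$$F(x)=\sigma'(f(x))\,\Phi(\rho(x))\,\sigma(x)^{-1}\tag{2.1}$$
is admissible, extends $\Phi$, and satisfies $\beta F=f$. ∎

Formula (2.1) is Veloso's. In his setting $\rho$ is the projection along the orbits, so every $f$ with $f_*V=V'$ and $f|_N=\phi$ qualifies. The use of transversals to singular orbits parallels [BLM] and [CY].

## 3. Proof of Theorem 1(a)

We treat $c=1$. For $c=0$, omit the variable $t$ below and use (F2) in place of Lemma 3.4.

Let $t$ be a first integral with $t(a)=0$ and $V=\ker dt$. Choose $t$ on $M'$ so that $t\circ\phi=t$.

Call a germ in variables $(t,w)\in\mathbb R\times\mathbb R^m$ *partially analytic* (p.a.) if it extends to a $C^\infty$ germ on $\mathbb R\times\mathbb C^m$ that is holomorphic in $w$. This class is closed under differentiation, under composition and implicit functions in $w$, and under flows of vector fields that preserve $t$.

We adapt Malgrange's gauge fixing to make all data p.a., and then solve a Cauchy problem in $t$.

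### 3.1 Two lemmas

The first lemma is a form of Quillen's theorem on the ellipticity of the Spencer complex (see [S]).

**Lemma 3.1.** *Let $g^k$ be elliptic and 2-acyclic, let $\xi\ne0$ be a real covector, and put $H=\ker\xi$.*

1. *For $j\ge k$ the following sequence is exact:*
$$0\to g^{j+1}\xrightarrow{\delta_H}H^*\otimes g^j\xrightarrow{\delta_H}\Lambda^2H^*\otimes S^{j-1}T^*\otimes T.$$
2. *If $u\in T^*\otimes R^k$ and $\xi\wedge u\in\delta(T^*\otimes g^{k+1})$, then $u\in\xi\otimes R^k+\delta g^{k+1}$.*

*Proof.* An element in the kernel of the first map has the form $\xi^{j+1}\otimes v$, and so is zero by ellipticity. Dually, $\bigoplus_{j\geq k}(g^j)^*$ is a finitely generated $S(H)$-module. Its Koszul homology is finite dimensional. Hence the middle cohomology $\mathcal H^j$ of the sequence vanishes for large $j$.

Choose $v$ with $\xi(v)=1$, and let $b\in H^*\otimes g^j$ be a cocycle. Then $\xi\wedge b$ is $\delta$-closed, so $\xi\wedge b=\delta\gamma$ with $\gamma\in T^*\otimes g^{j+1}$. This says that $\gamma|_H$ is a cocycle and that $b=\partial_v\gamma|_H-\delta_H(\gamma(v))$. So $\partial_v:\mathcal H^{j+1}\to\mathcal H^j$ is onto for $j\geq k$, which proves (1).

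For (2), let $\xi\wedge u=\delta\pi$. Then $\pi|_H$ is a cocycle. By (1), $\pi=\delta\gamma'+\xi\otimes\gamma$ with $\gamma\in g^{k+1}$. It follows that $\xi\wedge(u+\delta\gamma)=0$. ∎

**Lemma 3.2.** *Let $\omega(t,y)$ be a smooth germ at $0$ solving a p.a. system $\mathcal F(t,\omega,\partial\omega)=0$. If the linearized system has injective symbol at $0$, then $\omega$ is p.a.*

*Proof.* We use the parameter trick of Masuda and Angenent [A].

Let $A$ be the principal part of the linearization, frozen at $0$. Applying $A^*$ gives a determined p.a. system $\mathcal G(t,\omega,\partial\omega,\partial^2\omega)=0$. Its linearization has principal part $A^*A$ at $0$.

The operator $A^*A$ is strongly elliptic. On a ball, with zero Dirichlet data, it is an isomorphism $C^{2,1/2}\to C^{0,1/2}$. By scaling, the same holds for the linearization of $\mathcal G$ on a small ball $B$.

Take $\chi\in C_c^\infty(B)$ equal to $1$ near $0$. For small real $s$ put
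$$\omega_s(t,y)=\omega(t,y+\chi(t,y)s).$$
This change of variables preserves $t$ and the boundary values. The transformed equation is therefore holomorphic in $(s,\omega_s)$, as a map between complexified Hölder spaces. By the holomorphic implicit function theorem, $s\mapsto\omega_s\in C^{2,1/2}(\bar B)$ extends holomorphically.

Thus $\omega(t,s)=\omega_s(t,0)$ has an extension that is $C^2$ in $t$ and holomorphic in $s$. The extension still solves $\mathcal G=0$. Solving this equation for $\partial_t^2\omega$ and using Cauchy's estimates gives smoothness in $t$ by induction. ∎

### 3.2 Partially analytic charts

Fix coordinates $(t,y)\in\mathbb R\times\mathbb R^{n-1}$ at $a$ with $N=\{y=0\}$.

**Proposition 3.3.** *There is a germ $\sigma:(\mathbb R^n,0)\to(G^{k+1},1_a)$ such that $\alpha\sigma(t,y)=(t,0)$, the map $\beta\sigma$ is a local diffeomorphism preserving $t$, and $\sigma$ is p.a. Here we use the given coordinates on the source and the chart $(\beta\sigma)^{-1}$ on the target.*

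*Proof.* Let $B^l=G^l\cap\alpha^{-1}(N)$. It is fibred over the $t$-axis, and source and target have the same value of $t$. All maps into $B^l$ below preserve $t$.

Put $E=R_a^k$, fix an inner product on $E$, and choose a smooth trivialization $\iota_t:E\to R^k_{(t,0)}$ with $\iota_0=\mathrm{id}$. For a map $\sigma$ into $B^{k+1}$, admissibility makes $\omega=\iota_t^{-1}\sigma^*\theta$ an $E$-valued 1-form. Start with a map $\sigma^0$ such that $\beta\sigma^0=\mathrm{id}$ and $\sigma^0(0)=1_a$, and call its form $\omega^0$.

Translate the source of each jet to the origin. Then $\sigma(x)$ becomes a polynomial map $h_x$ of degree at most $k+1$. The form $\hat\omega=\iota_t\omega+dt\otimes\partial_t$ satisfies
$$\partial_vh_x=Dh_x\cdot\hat\omega(v)\quad\text{modulo terms of degree}>k,\tag{3.1}$$
where $\partial_v$ acts on the parameter $x$. Let $e$ be the degree zero part of $\hat\omega$. For $\sigma^0$ we have $e(0)=I$.

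*Step 1: fixing the gauge.* Let $\Pi$ be the orthogonal projection of $\mathbb R^{n*}\otimes E$ onto $(\delta g^{k+1}_a)^\perp$. We impose
$$(1-\Pi)\omega=(1-\Pi)\omega^0(0),\qquad \sum_i\partial_i\big(\omega(\partial_i)\big)=b,\tag{3.2}$$
with a constant $b$ to be chosen.

Write $\bar\sigma=\pi_k\sigma$. The value $\omega(x)$ depends only on $j^1_x\bar\sigma$ and on the lift $\sigma(x)$ of $\bar\sigma(x)$. Consider the data of $\sigma^0$ at $0$. By (3.1), varying the lift in the direction $\gamma\in g_a^{k+1}$ changes $\omega$ by $-\delta\gamma$. Varying $d\bar\sigma$ by $p\in\mathbb R^{n*}\otimes E$ changes $\omega$ by $p$.

By the implicit function theorem, the first equation of (3.2) determines the lift as a smooth function of $j^1\bar\sigma$. With this lift, the variation $p$ changes $\omega$ by $\Pi p$.

The second equation is now a determined second order system for $\bar\sigma$. Its symbol at $\xi$ has the quadratic form $r\mapsto|\Pi(\xi\otimes r)|^2$. This is positive definite, since $\xi\otimes r=\delta\gamma$ forces $\delta_H\gamma=0$ and hence $\gamma=0$.

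Choose $b$ so that $j_0^2\bar\sigma^0$ satisfies the system. By (F3), there is a smooth solution with this 2-jet. Its lift $\sigma$ satisfies (3.2), and $\sigma(0)=1_a$, $d(\beta\sigma)_0=I$, $e(0)=I$.

*Step 2: $\omega$ is p.a.* Lift $\sigma$ smoothly to $B^{k+2}$, and let $\hat\omega^+$ be the corresponding form of order $k+1$. Equality of mixed derivatives in (3.1), taken one order higher, gives the structure equation
$$d\hat\omega(v,w)=[\hat\omega^+(v),\hat\omega^+(w)].$$

Choose a smooth splitting $R^{k+1}|_N\cong R^k|_N\oplus g^{k+1}|_N$. Let $\pi$ be the $g^{k+1}$-component of $\hat\omega^+-dt\otimes\partial_t$. After applying a smooth left inverse of $\iota_t$, the structure equation becomes
$$d\omega=C(t,\omega)+\iota_t^{-1}\delta_e\pi,\qquad \delta_e\pi(v,w)=\partial_{e(v)}\pi(w)-\partial_{e(w)}\pi(v).$$
Here $C$ is polynomial and $e$ is affine in $\omega$, with coefficients smooth in $t$.

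For invertible $e$, the kernel of $\delta_e$ on $\mathbb R^{n*}\otimes g^{k+1}_{(t,0)}$ is isomorphic to $g^{k+2}_{(t,0)}$. So $\delta_e$ has constant rank. The orthogonal projection $\Pi_2(t,e)$ onto the complement of the image of $\iota_t^{-1}\delta_e$ is therefore p.a., and
$$\Pi_2(t,e)\big(d\omega-C(t,\omega)\big)=0.\tag{3.3}$$

Consider the first order p.a. system formed by (3.3), the second equation of (3.2), and the derivatives of the first equation of (3.2). Let $u$ lie in the kernel of its symbol at $(0,\xi)$. Then $u$ is orthogonal to $\delta g^{k+1}_a$ and to $\xi\otimes E$, and $\xi\wedge u\in\delta(T^*\otimes g_a^{k+1})$. Lemma 3.1(2) gives $u=0$. By Lemma 3.2, $\omega$ is p.a.

*Step 3: $\sigma$ is p.a.* The form $\hat\omega$ does not depend on the target chart. In the new chart, write $h_x=x+h_1+\dots+h_{k+1}$ with $h_j$ homogeneous of degree $j$. The degree zero part of (3.1) gives $h_1=e^{-1}$. The degree $j$ part, for $1\le j\le k$, gives
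$$Dh_{j+1}\cdot e(v)=\partial_vh_j-\sum_{i=1}^jDh_i\cdot\hat\omega_{j+1-i}(v).$$
By induction, all $h_j$ are p.a. ∎

### 3.3 Solving the equivalence equation

**Lemma 3.4.** *Let $\Sigma\subset J^k(\mathbb R^n,\mathbb R^n)$ be a formally integrable equation with elliptic, 2-acyclic symbols. Suppose it has a p.a. parametrization by fibred coordinates $(t,y,u)$. Then each point of its prolongation $\Sigma^{(1)}$ over $0$ is the $(k+1)$-jet of a smooth solution.*

*Proof.* View $\Sigma^{(1)}$ as a p.a. affine subbundle of $J^1\Sigma$. It is a first order system for $u(t,y)$, with symbol $g^{k+1}$ and prolongations $\Sigma^{(r+1)}$. Its solutions are the $k$-jet sections of solutions of $\Sigma$.

Take $H=\ker dt$. Since $\delta_H$ is injective on $g^{k+1}$, the system has the form
$$u_t=\mathsf G(t,y,u,u_y),\qquad \mathsf K(t,y,u,u_y)=0.$$
Here $\mathsf G$ and $\mathsf K$ are p.a. and affine in $u_y$, and $\partial\mathsf K/\partial u_y$ is onto.

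Let $\mathcal T$ be the system $\mathsf K=0$ on the slices $t=\text{const}$. By Lemma 3.1(1) and induction, its $r$-th prolonged symbol is $g^{k+r+1}$.

Restriction of jets to slices is a bijection $\Sigma^{(r+1)}\to\mathcal T^{(r)}$. This is clear for $r=0$. At each further step the fibres on the left are nonempty, and restriction is an affine map on fibres whose linear part is bijective. So $\mathcal T$ is formally integrable.

By (F2), $\mathcal T$ has an analytic solution on $t=0$ with the prescribed 1-jet at $0$. With these initial data, solve $u_t=\mathsf G$ by (F4). The solution is real by uniqueness, and p.a. by differentiating the equation.

It remains to show that $\kappa=\mathsf K(t,y,u,u_y)$ vanishes. We have $\kappa_t=\mathsf Z(t,y,u,u_y,u_{yy})$, where
$$\mathsf Z=\mathsf K_t+\mathsf K_u\mathsf G+\mathsf K_{u_y}D_y\mathsf G$$
and $D_y$ is the total derivative. The function $\mathsf Z$ vanishes on $\mathcal T^{(1)}$, because $\Sigma^{(2)}$ maps onto $\mathcal T^{(1)}$.

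By constancy of rank, $\mathcal T^{(1)}$ is cut out by $\mathsf K$ and certain components of $D_y\mathsf K$ which, together with $t$, form part of a p.a. coordinate system. Hadamard's lemma now gives
$$\kappa_t=B_0\kappa+\sum_iB_i\,\partial_{y_i}\kappa$$
with p.a. coefficients. Since $\kappa|_{t=0}=0$, uniqueness in (F4) gives $\kappa=0$. ∎

**Proof of Theorem 1(a).** Apply Proposition 3.3 to both equations and use the new charts. The bundle $R'^k_{(t,y)}=\sigma'(t,y)_*R'^k_{\alpha\sigma'(t,y)}$ has a p.a. frame. The section
$$F(t,y)=\sigma'(t,y)\,\Phi(t)\,\sigma(t,y)^{-1}$$
is admissible and p.a., with $\beta F=\mathrm{id}$ and $F(0)=\Phi(a)$. Near $F(0)$ put
$$\tilde\Sigma=\{YF(x):Y\in G'^{k+1},\ \alpha Y=x\},\qquad \Sigma=\pi_k\tilde\Sigma .$$
The inclusion of $\tilde\Sigma$ in $Q^{k+1}$ is admissible.

The manifold $\Sigma$ is swept out from $\pi_kF$ by the flows of the right invariant vector fields of a p.a. frame of $R'^k$. These flows preserve $t$. So $\Sigma$ has a p.a. parametrization, and $\dim\Sigma=n+\operatorname{rk}R^k$.

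Let $X=j_x^{k+1}h\in\tilde\Sigma$. Admissibility gives $T_{\pi_kX}\Sigma\subset\theta_X^{-1}(R_x^k)$, and equality holds by dimension. This has two consequences. First, $\ker\theta_X$ is tangent to $\Sigma$, so $X\in\Sigma^{(1)}$. Second, the symbol of $\Sigma$ at $\pi_kX$ is $(1\otimes Dh)g_x^k$.

By (F2), $\Sigma$ is formally integrable. Moreover $\tilde\Sigma$ is open in $\Sigma^{(1)}$, since both have dimension $n+\operatorname{rk}R^{k+1}$.

Lemma 3.4 gives a solution $h$ with $j_a^{k+1}h=\Phi(a)$. Near $a$, the section $j^{k+1}h$ lies in $\tilde\Sigma$. Hence $h_*R^k=R'^k$ and $t\circ h=t$. ∎

## 4. Proof of Theorem 2

The notation of this section is independent of the preceding ones. A dot denotes the bilinear pairing on $\mathbb C^{60}$.

**Proposition 4.1.** *Let $D\subset\mathbb C$ be an open disc, $r\in\mathbb N$ and $\varepsilon>0$. There exist:*

* *a $60\times60$ operator $L(\lambda)=\partial_{\bar x}+B_1\partial_x+B_2\partial_{\bar x}+\lambda B_3+B_4$, with $B_i\in C_c^\infty(D)$ and $\|B_i\|_{C^r}\le\varepsilon$;*
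* *an entire function $v(\lambda)$, with values in the continuous functions supported in a fixed compact subset of $D$, such that $\|v(\lambda)\|_\infty\le C\exp(C|\lambda|^{11/12})$ for some $C$;*
* *functions $w,\varphi\in C_c^\infty(D,\mathbb C^{60})$ and a number $\lambda_0>0$;*

*such that $L(\lambda)v(\lambda)=w$ in the sense of distributions for every $\lambda$, and*
$$\|w\|_{L^1}\le\varepsilon,\qquad\|\varphi\|_{C^r}\le\varepsilon e^{-r\lambda_0},\qquad\Big|\int\varphi\cdot v(\lambda_0)\Big|\ge1 .$$

**Proposition 4.1 implies Theorem 2.** Take disjoint discs $D_\nu\not\ni0$, $\nu\geq1$, shrinking to $0$. Apply the proposition to $D_\nu$ with $r=\nu$ and $\varepsilon=10^{-\nu}$, obtaining $L_\nu,v_\nu,w_\nu,\varphi_\nu,\lambda_\nu$. Put
$$L=\partial_{\bar x}+\sum_\nu(L_\nu-\partial_{\bar x}),\qquad f=\sum_\nu\varphi_\nu(x)e^{\lambda_\nu z}.$$
Both series converge in $C^\infty$. Let $P(\lambda)$ be minus the formal transpose of $L(\lambda)$ in $x$, and let $P=P(\partial_z)$. It has the stated form.

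Suppose $u$ is a solution near $0$. Write $v_\nu=\sum_mv_{\nu,m}\lambda^m$. Since $v_\nu$ has order less than one, $m!\|v_{\nu,m}\|_\infty=O(\delta^m)$ for every $\delta>0$. So the series
$$\ell_\nu(h)=\sum_m\int\partial_z^mh(x,0)\cdot v_{\nu,m}(x)$$
converges absolutely whenever $h$ is smooth and holomorphic in $z$ near $\bar D_\nu\times\{0\}$.

The equation $L(\lambda)v_\nu=w_\nu$ says that $L(0)v_{\nu,0}=w_\nu$ and $L(0)v_{\nu,m}+B_3v_{\nu,m-1}=0$ for $m\ge1$. After integration by parts the series for $\ell_\nu(Pu)$ telescopes. For large $\nu$ we get
$$\ell_\nu(Pu)=-\int u(x,0)\cdot w_\nu(x),$$
which tends to $0$. But $|\ell_\nu(f)|=|\int\varphi_\nu\cdot v_\nu(\lambda_\nu)|\ge1$, a contradiction. ∎

We now prove the proposition. An affine change of $x$ alters the norms only by factors depending on $D$ and $r$, so we take $D=\{|x|<3\}$.

The idea is to send a wave $q$ times through a layer that amplifies it by about $\exp(\eta\lambda^{11/12})$, using a new angular frequency each time. All these frequencies are then absorbed by a cascade of the kind used by Pliś [P] and Cohen (see [H, §13.6]) to violate unique continuation.

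### 4.1 The free system

Write $x=e^{t+i\vartheta}$, $\Theta=i\partial_\vartheta$ and $\mathbf e_\tau=e^{-i\tau\vartheta}$. Then
$$2\bar x\partial_{\bar x}=\partial_t+\Theta,\qquad\Theta\mathbf e_\tau=\tau\mathbf e_\tau .$$

Let $\epsilon_0,\dots,\epsilon_{11}$ be the standard basis of $\mathbb C^{12}$. Define $S=S(\tau)$ by $S\epsilon_j=\epsilon_{j+1}$ for $j<11$ and $S\epsilon_{11}=\tau\epsilon_0$. Its eigenvalues are the twelfth roots of $\tau$. The matrices $S^{10}$ and $S^{11}$ are affine in $\tau$, and their $\tau$-coefficients strictly lower the index $j$. Put
$$W_0=W_1=\begin{pmatrix}0&S^{11}\\ tS^{11}+S^{10}&0\end{pmatrix},\qquad W_2=0 .$$

Split $\mathbb C^{60}=\mathbb C^{24}\oplus\mathbb C^{24}\oplus\mathbb C^{12}$ into *blocks* $a=0,1,2$. Fix $\kappa\in C_c^\infty((-5,1))$ equal to $1$ on $[-4,0]$, and $0\le\psi\in C_c^\infty((-3,-2))$ with $\int\psi=1$. For $\eta>0$ let
$$M_a(t,\tau)=-\tau I+\eta\kappa(t)\big(ia\tau I+W_a(t,\tau)\big),\qquad M=M_0\oplus M_1\oplus M_2.$$
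Our operator is
$$L(\lambda)=\frac1{2\bar x}\Big(\partial_t-M(t,\Theta)+\eta\psi(t)\big(0\oplus0\oplus S(\lambda)^{11}\big)-\mathcal C(t,\vartheta)\Big),\tag{4.1}$$
where $\mathcal C$ will be a matrix supported in $-4\le t\le0$.

Fix $\eta$ so small that, when $\mathcal C=0$, the coefficients satisfy $\|B_i\|_{C^r}\le\varepsilon/2$. For each large even integer $q$ we construct a matrix $\mathcal C$, with $\mathcal C\to0$ in $C^\infty$ as $q\to\infty$. Below, positive constants $C,c$ may depend on $\eta$, but not on $q$ or on the indices $m,n,j$.

A *free solution* of frequency $\tau$ in block $a$ is a solution of $y'=M_a(t,\tau)y$.

### 4.2 Couplings

Let $a\ne b$ be blocks. Let $\sigma,\sigma'$ be integers, and let $T\ge\max(|\sigma|,|\sigma'|)+q$. Let $J=[t_*,t_*+1/T]\subset[-4,0]$ be disjoint from $\operatorname{supp}\psi$. For $0\le j\le q$, let $U_j$ and $\tilde U_j$ be the fundamental matrices of $M_a(t,\sigma+j)$ and $M_b(t,\sigma'+j)$ that equal $I$ at $t_*$.

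**Lemma 4.2.** *For any linear maps $X_0,\dots,X_q$ from block $a$ to block $b$, there is a smooth matrix $Z(t)$ supported in $J$ such that*
$$\int\tilde U_j^{-1}ZU_j\,dt=X_j\quad(0\le j\le q),$$
$$\|Z\mathbf e_{\sigma'-\sigma}\|_{C^m}\le T^{C(q+m+1)^2}\max_j|X_j|\quad(m\ge0).$$

*Proof.* Denote the integral by $\mathcal I_j(Z)$. On $J$, the matrix $\partial_\tau M_a$ is $(-1+i\eta a)I$ plus a nilpotent matrix. Hence the operator
$$\mathcal SX=(\partial_\tau M_b)X-X(\partial_\tau M_a)$$
is $i\eta(b-a)$ times the identity plus a nilpotent operator. It has an inverse that is polynomial in $t$. Put
$$\mathcal KX=X'-M_b(t,\sigma')X+XM_a(t,\sigma),\qquad\mathcal L=\mathcal K\mathcal S^{-1}.$$
We have $(\tilde U_j^{-1}XU_j)'=\tilde U_j^{-1}(\mathcal KX-j\mathcal SX)U_j$. So $\mathcal I_j(\mathcal LX)=j\,\mathcal I_j(X)$ for smooth $X$ supported in $J$.

Let $\chi_0$ be the multiple of $\exp(-1/(s(1-s)))$ on $(0,1)$ with integral $1$, extended by zero. It satisfies $\|\chi_0\|_{C^m}\le C^{(m+1)^2}$. Put
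$$Z_j=T\chi_0\big(T(t-t_*)\big)\,\tilde U_jX_jU_j^{-1},\qquad Z=\sum_{j=0}^q\ \prod_{\substack{0\le h\le q\\h\ne j}}\frac{\mathcal L-h}{j-h}\,Z_j .$$
By Lagrange interpolation, $\mathcal I_j(Z)=\mathcal I_j(Z_j)=X_j$.

For the estimate use the norms $\|X\|_m=\max_{p\le m}T^{-p}\sup_J|X^{(p)}|$, which satisfy $\|XY\|_m\le2^m\|X\|_m\|Y\|_m$. The matrices $M_a,M_b$ involved are affine in $t$, with coefficients $O(T)$. By Gronwall's inequality and induction, $U_j^{\pm1}$ and $\tilde U_j^{\pm1}$ have $m$-norm at most $C^{(m+1)^2}$. Thus
$$\|Z_j\|_m\le TC^{(m+1)^2}|X_j|,\qquad\|(\mathcal L-h)X\|_m\le C^{m+1}T\|X\|_{m+1}.$$
Applying the second bound $q$ times, and using $T\geq2$ and $|\sigma'-\sigma|\le2T$, gives the estimate. ∎

We call the term $Z\mathbf e_{\sigma'-\sigma}$ a *coupling* at $t_*$ from $(a,\sigma)$ to $(b,\sigma')$. The matrix $\mathcal C$ will be a sum of couplings with disjoint intervals $J$.

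A coupling does not affect block $a$. Suppose that on $J$ this block equals $\sum_{j=0}^qy_j(t)\mathbf e_{\sigma+j}$ with $y_j$ free. Then the coefficient of $\mathbf e_{\sigma'+j}$ in block $b$ is free on each side of $J$. By variation of constants,
$$(\text{free solution on the right})-(\text{free solution on the left})=\tilde U_jX_j\,y_j(t_*).\tag{4.2}$$

### 4.3 The absorbing layer

Put $K=q^9$.

**Lemma 4.3.** *For large even $q$ there is a smooth sum $\mathcal C_0$ of couplings between blocks $0$ and $1$, supported in $-1<t\le0$, such that $\mathcal C_0\to0$ in $C^\infty$ as $q\to\infty$ and the following holds. For $0\le j\le q$, the system*
$$\partial_tV=(M(t,\Theta)+\mathcal C_0)V$$
*has a solution $V_j$ on $-4\le t<0$, with values in blocks $0$ and $1$, that tends uniformly to $0$ as $t\to0$. For $t\le-1$ it equals $Y_j(t)\mathbf e_{K+j}$, where $Y_j$ is free in block $0$ and $|Y_j(-4)|=1$.*

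*Proof.* Let $n\ge q^3$ and $0\le j\le q$. Put $\tau=n^3+j$ and $s=\tau^{1/12}$, and let $a_n\in\{0,1\}$ be the parity of $n$. Let $\mathbf u$ be a unit eigenvector of $S(\tau)$ with eigenvalue $s$. The function
$$y(t)=\operatorname{Ai}\big((\eta s^{11})^{2/3}(t+1/s)\big)$$
solves $y''=\eta^2s^{22}(t+1/s)y$. Hence, for any $\gamma_{n,j}>0$,
$$Y_{n,j}=\gamma_{n,j}\,e^{(-1+i\eta a_n)\tau t}\Big(y\,\mathbf u,\ \frac{y'}{\eta s^{11}}\,\mathbf u\Big)$$
is a nonzero free solution on $[-4,0]$, of frequency $\tau$ in block $a_n$. Put $A_{n,j}=\gamma_{n,j}e^{-\tau t}y$.

Let $t_n=-n^{-1/4}$ and $I_n=[t_{n+2},t_{n+3}]$, so that $|I_n|\sim\frac14n^{-5/4}$. Since $j\le n^{1/3}$, we have $1/s=-t_n+o(n^{-5/4})$.

On $I_{n-1}\cup I_n$, the argument of $\operatorname{Ai}$ is therefore at least $cn^{7/12}$. As $\xi\to+\infty$, $\operatorname{Ai}(\xi)>0$ and $\operatorname{Ai}'(\xi)/\operatorname{Ai}(\xi)\sim-\sqrt\xi$. So on this interval, uniformly in $j$,
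$$A_{n,j}\le|Y_{n,j}|\le2A_{n,j},\qquad \frac{A_{n,j}'}{A_{n,j}}=-\tau-(1+o(1))\,\eta n^{11/4}\sqrt{t-t_n}.\tag{4.3}$$

On $I_n$ both $\sqrt{t-t_n}$ and $\sqrt{t-t_{n+1}}$ are $O(n^{-5/8})$, and their difference is at least $cn^{-5/8}$. Hence for large $q$,
$$\Big(\log\frac{A_{n+1,j}}{A_{n,j}}\Big)'\ge cn^{17/8}-(3n^2+3n+1)\ge \tfrac c2\,n^{17/8}\quad\text{on }I_n.\tag{4.4}$$

Choose the $\gamma_{n,j}$ so that $|Y_{q^3,j}(-4)|=1$ and $A_{n+1,j}=A_{n,j}$ at the midpoint of $I_n$. Let $t_n^-$ and $t_n^+$ be the points one quarter and three quarters of the way along $I_n$. By (4.3) and (4.4),
$$\frac{|Y_{n+1,j}(t_n^-)|}{|Y_{n,j}(t_n^-)|}\le2e^{-cn^{7/8}},\qquad\frac{|Y_{n,j}(t_n^+)|}{|Y_{n+1,j}(t_n^+)|}\le2e^{-cn^{7/8}}.\tag{4.5}$$

For each $n\ge q^3$, insert two couplings with $T=2(n+1)^3$:

* at $t_n^-$, from $(a_n,n^3)$ to $(a_{n+1},(n+1)^3)$, with $X_jY_{n,j}(t_n^-)=Y_{n+1,j}(t_n^-)$;
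* at $t_n^+$, from $(a_{n+1},(n+1)^3)$ to $(a_n,n^3)$, with $X_jY_{n+1,j}(t_n^+)=-Y_{n,j}(t_n^+)$.

Their intervals have length less than $|I_n|/4$. Choose the $X_j$ of rank one, with norms equal to the ratios in (4.5). Since $q\le n^{1/3}$, Lemma 4.2 bounds the $C^m$ norms of these couplings by
$$\exp\big(C(n^{1/3}+m+1)^2\log n-cn^{7/8}\big).$$
For each $m$ this bound is summable in $n$ and independent of $q$. So the sum $\mathcal C_0$ is smooth and tends to $0$ in $C^\infty$.

Let $V_j$ be the solution that starts as $Y_{q^3,j}\mathbf e_{K+j}$. It enters $I_n$ as $Y_{n,j}\mathbf e_{n^3+j}$. By (4.2), the first coupling creates $Y_{n+1,j}\mathbf e_{(n+1)^3+j}$, and the second removes $Y_{n,j}\mathbf e_{n^3+j}$.

Variation of constants on the two short intervals gives $|V_j|\le C\max(A_{n,j},A_{n+1,j})$ on $I_n$. These maxima fit together into a continuous function. By (4.3), its logarithmic derivative on $I_n$ is at most $-n^3$. Since $\sum n^3|I_n|=\infty$, we get $V_j\to0$ uniformly. ∎

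### 4.4 The amplifying loop

On $[-4,0]$, a free solution of frequency $|\tau|\le2K$ changes its norm by a factor at most $e^{CK}$.

The matrix $M_2$ is scalar. Let $\zeta_j$ be the scalar solution of $\zeta'=M_2(t,-K+j)\zeta$ with $\zeta_j(-2)=1$.

Let $\mu=e^{-C_1K}$. Add to $\mathcal C_0$ two more couplings, both with $T=2K$ and $X_q=0$:

* at $-2$, from $(0,K)$ to $(2,-K)$, with $X_jY_j(-2)=-\mu\epsilon_0$ for $j<q$;
* at $-4$, from $(2,-K)$ to $(0,K+1)$, with $X_j=\mu\,\zeta_j(-4)^{-1}Y_{j+1}(-4)\,\epsilon_0^*$ for $j<q$.

For a large constant $C_1$ we can take $|X_j|\le e^{-K}$. By Lemma 4.2, both couplings tend to $0$ in $C^\infty$. This completes the definition of $\mathcal C$, and for large $q$ the operator (4.1) satisfies $\|B_i\|_{C^r}\le\varepsilon$.

Put
$$g(\lambda)=\epsilon_0^*\exp\big(\eta S(\lambda)^{11}\big)\epsilon_0=\sum_{m\ge0}\frac{\eta^{12m}\lambda^{11m}}{(12m)!},\qquad\Gamma=\mu^2g(\lambda).$$
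Averaging the exponential series over the twelfth roots of unity gives
$$g(\lambda)\sim\tfrac1{12}\exp(\eta\lambda^{11/12})\qquad(\lambda\to+\infty).\tag{4.6}$$

Set $v=0$ for $t\ge0$, and define it for $t<0$ in three steps.

1. For $-3\le t<0$, blocks $0$ and $1$ equal $\sum_{j=0}^q\Gamma^jV_j$.

2. Block $2$ is the solution of its equation that vanishes for $t\ge-1$. It is driven by the coupling at $-2$. Crossing $\operatorname{supp}\psi$ from right to left multiplies it by $\exp(\eta S(\lambda)^{11})$. So by (4.2), for $t\le-3$ it equals
$$\mu\sum_{j<q}\Gamma^j\zeta_j(t)\exp\big(\eta S(\lambda)^{11}\big)\epsilon_0\,\mathbf e_{-K+j}.$$
For $t\le-5$ this is a combination of the monomials $x^{K-j}$, so it is smooth at $x=0$.

3. For $t\le-3$, block $1$ is zero. In block $0$, for $0\le j<q$, the coefficient of $\mathbf e_{K+j+1}$ is the solution that vanishes for $t\le-4$ and is driven by the coupling at $-4$. By (4.2), it equals $\Gamma^{j+1}Y_{j+1}$ to the right of that coupling, which agrees with step 1. The coefficient of $\mathbf e_K$ is $\chi Y_0$, where $\chi$ is a fixed smooth function equal to $0$ for $t\le-4$ and to $1$ for $t\ge-3$.

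The cutoff $\chi$ causes the only error. Thus in $|x|<1$,
$$L(\lambda)v(\lambda)=w:=\frac{\chi'Y_0\,\mathbf e_K}{2\bar x}.$$
The function $w$ is independent of $\lambda$, and $\|w\|_{L^1}\le e^{CK}$. Since $v\to0$ uniformly as $|x|\to1$, the equation holds on $\mathbb C$ in the sense of distributions.

The function $v$ depends polynomially on the entries of $\exp(p\eta S(\lambda)^{11})$, $0\le p\le1$. Let $\rho=(1+|\lambda|)^{1/12}$. In the norm in which the $\epsilon_j$ are orthogonal of length $\rho^j$, we have $\|S(\lambda)\|\le\rho$. So these entries are at most $\rho^{11}e^{\eta\rho^{11}}$ in modulus. This gives the required growth of $v$, with constants depending on $q$.

Finally, fix a nonzero $\chi_1\ge0$ in $C_c^\infty((-2,-1))$, and put
$$\varphi=\chi_1\overline{Y_q\,\mathbf e_{K+q}},\qquad\lambda_0=qK=q^{10}.$$
Then $\|\varphi\|_{C^r}\le C_re^{CK}$. Note that $q\lambda_0^{11/12}=q^{1/6}\lambda_0$. By orthogonality of the $\mathbf e_\tau$ and (4.6),
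$$\int\varphi\cdot v(\lambda_0)=2\pi\big(\mu^2g(\lambda_0)\big)^q\int\chi_1|Y_q|^2e^{2t}\,dt\ \ge\ \exp\big((\eta q^{1/6}-C)\lambda_0\big).$$

Multiply $v$ and $w$ by $e^{-\lambda_0}$, and multiply $\varphi$ by $e^{-(r+1)\lambda_0}$. For large $q$, all three inequalities of Proposition 4.1 hold. This proves the proposition and Theorem 2. ∎

## 5. Proof of Theorem 1(b)

### 5.1 Formal properties of the system

Since $|A_1|+|A_2|<1$, the operator $P$ is elliptic in the $x$-directions. So at each nonzero real covector, the symbol of $P$ or of $\partial_{\bar z}$ is invertible. Hence $(P,\partial_{\bar z})$ has injective symbol, and its Koszul complex is elliptic.

Let $f_0$ be smooth with $\partial_{\bar z}f_0=0$. At any point, expand $h$ in the centred variables $x,\bar x,z,\bar z$ and consider
$$\partial_{\bar z}h=0,\qquad Ph=f_0.\tag{5.1}$$
The first equation says that $\bar z$ does not occur. The coefficient of $\partial_{\bar x}$ in $P$ is invertible. So the second equation determines all terms containing $\bar x$, by induction on the total degree and then on the power of $\bar x$.

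Thus formal solutions correspond bijectively to their *Cauchy data*, the terms in $x,z$ alone. The same holds for $l$-jets satisfying (5.1) to order $l-1$. In particular the system is formally integrable.

The Koszul complex is also formally exact in positive degrees. Indeed, $\partial_{\bar z}$ is onto on formal series, and this reduces exactness to solving (5.1) formally.

With $d=60$, the symbol $g^l$ has real dimension $2d(l+1)$. The elements of $g^1$ that vanish on $\partial/\partial\operatorname{Re}z$ form a subspace of dimension $2d$. Those that also vanish on $\partial/\partial\operatorname{Re}x$ are zero, by ellipticity. Since $\dim g^2=6d=4d+2d$, Cartan's test shows that the symbol is involutive, and hence 2-acyclic.

### 5.2 The two Lie equations

We encode the linear system in a Lie equation, in the spirit of [GS]. Let $M=\mathbb C_x\times\mathbb C_z\times\mathbb C^{60}_u$, viewed as a real manifold. For $f_0\in\{0,f\}$, let $R_{f_0}\subset J^1TM$ be the first order equation for the vector fields with components
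$$(0,\ b,\ h(x,z)),\qquad b\in\mathbb C\text{ constant},\qquad\partial_{\bar z}h=0,\qquad Ph=bf_0 .$$

By §5.1, $R_{f_0}$ is formally integrable, with an elliptic and involutive symbol. The bracket of two formal solutions is $(0,0,b\tilde h_z-\tilde bh_z)$. Since $P$ commutes with $\partial_z$,
$$P(b\tilde h_z-\tilde bh_z)=(b\tilde b-\tilde bb)\,\partial_zf_0=0 .$$
So $R_{f_0}$ is a Lie equation. Its orbits are the level sets of $x$, which have codimension $2$.

**They are formally isomorphic.** Fix $l\ge1$ and let $f_1=\int_0^zf\,dz$. For $p\in\mathbb C^2$, let $\varphi_p$ be the Taylor polynomial of degree $l+1$ of the formal solution at $p$ of
$$P\varphi=f_1,\qquad\partial_{\bar z}\varphi=0$$
with zero Cauchy data. It depends smoothly on $p$, and $\varphi_p(p)=0$. Let $F(p,u)$ be the $(l+1)$-jet at $(p,u)$ of the map
$$(x,z,u)\mapsto(x,z,u+\varphi_p(x,z)).$$

Then $\beta F=\mathrm{id}$, and $F_*$ sends $(0,b,h)$ to $(0,b,h+b\,\partial_z\varphi_p)$. The $l$-jet of $P\varphi_p-f_1$ at $p$ vanishes. Hence $F_*R_0^l=R_f^l$.

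Let $\dot\varphi_p$ denote a derivative with respect to the parameter $p$. Differentiating the vanishing just noted shows that the $(l-1)$-jet of $P\dot\varphi_p$ at $p$ vanishes. So the values $j^l(0,0,\dot\varphi_p)$ of $F^*\theta$ lie in $R_0^l$.

Thus $F$ is admissible, for every $l$. For $l=1$, its restriction to the $x$-plane is an isomorphism along transversals.

**They are not isomorphic.** By Theorem 2, every solution germ of $R_f$ at $0$ has $b=0$. These germs form an abelian Lie algebra.

On the other hand, (F3) gives a solution $h_0(x)$ of the determined elliptic system $P(1)h_0=0$ with $h_0(0)\ne0$. The fields $(0,1,0)$ and $(0,0,e^zh_0)$ solve $R_0$, and their bracket is $(0,0,e^zh_0)\ne0$. So no germ of a diffeomorphism fixing $0$ carries $R_0$ to $R_f$.

For $c>2$, take the product of $M$ with $\mathbb R^{c-2}$. Require the vector fields to be independent of the new variables and to have no components along them. The symbols and all the arguments above are unchanged. ∎
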